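# The one-dimensional Hubbard model at all temperatures: a proof of Takahashi's equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1972 Takahashi derived integral equations for the free energy of the Hubbard chain from the string hypothesis. We prove that they have a unique solution and give the exact free energy for every temperature, nonzero coupling, chemical potential and magnetic field. We deduce that charge in the Mott phase is thermally activated with the Lieb–Wu gap, and that the free energy obeys the conformal $T^2$ law with central charge one. Neither the string hypothesis nor completeness of the Bethe ansatz is used.

## 1. Results

Fix $U=4u>0$ and set
$$H_L=-\sum_{j<L}\sum_\sigma(c^\dagger_{j\sigma}c_{j+1,\sigma}+\text{h.c.})+u\sum_{j\le L}(2n_{j\uparrow}-1)(2n_{j\downarrow}-1),$$
$$\mathcal P(\beta,a,b)=\lim_{L\to\infty}\frac1L\ln\operatorname{Tr}e^{-\beta H_L+\mathcal N},\qquad \mathcal N=\sum_j\big[a(n_{j\uparrow}-n_{j\downarrow})+b(n_{j\uparrow}+n_{j\downarrow}-1)\big].$$
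Thus $a/\beta$ is the magnetic field and $b/\beta$ is the chemical potential measured from half filling. By symmetry $\mathcal P$ is even in $a$ and in $b$, so we take $a,b\ge0$. Negative $\beta$ describes the attractive model, since the sign of the hopping is irrelevant.

Integrals over $k$ run over $[-\pi,\pi]$. Put $\ell(t)=\ln(1+e^t)$, $G(x)=\sqrt{1-x^2}$ (principal branch), and $G_n(x)=\operatorname{Re}G(x+inu)$ for real $x$. Define
$$s(x)=\frac1{4u\cosh(\pi x/2u)},\qquad K(x)=\frac u{\pi(x^2+u^2)},\qquad \kappa(k)=-2\cos k-4(s*G_1)(\sin k),$$
$$\sigma_0(x)=\int s(x-\sin k)\frac{dk}{2\pi},\qquad \rho_0(k)=\frac1{2\pi}+\cos k\,(K*\sigma_0)(\sin k),\qquad e_0=-2\int\rho_0\cos k\,dk .$$
Note that $\int s=1/2$. Given a continuous periodic function $d(k)$, consider the following system for bounded continuous functions $(y_n)_{n\in\mathbb Z}$ on $\mathbb R$:
$$\begin{aligned}
\ln\zeta(k)&=d(k)+y_0(\sin k),\\
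y_0&=s*\big(\ell(y_{-1})-\ell(y_1)\big),\\
y_{\pm1}&=s*\ell(y_{\pm2})-\int s(\,\cdot-\sin k)\cos k\;\ell(\mp\ln\zeta(k))\,dk,\\
y_n&=s*\big(\ell(y_{n-1})+\ell(y_{n+1})\big),\qquad |n|\ge2 .
\end{aligned}\tag{1}$$
For $d=\beta\kappa$ these are Takahashi's equations [1], with $\eta_n=e^{y_n}$ and $\eta'_n=e^{y_{-n}}$. For a solution put
$$\mathcal I=\int\rho_0\ln(1+\zeta)\,dk+\int\sigma_0\,\ell(y_1)\,dx .$$

**Theorem 1.** Let $\beta\in\mathbb R$, $a,b\ge0$ and $d=\beta\kappa$. Then (1) has exactly one real solution with $y_n/n\to2a$ and $y_{-n}/n\to2b$ uniformly as $n\to+\infty$. For this solution,
$$\mathcal P(\beta,a,b)=\beta(u-e_0)+\mathcal I .$$

At zero field let $\mathcal F(T,\mu)=-T\mathcal P(1/T,0,\mu/T)$. The density is $n(T,\mu)=1-\partial_\mu\mathcal F$. With $I_0,I_1$ the modified Bessel functions, put
$$\mu_c=\frac2u\int_1^\infty\frac{\sqrt{t^2-1}}{\sinh(\pi t/2u)}\,dt,\qquad v=\frac{2I_1(\pi/2u)}{I_0(\pi/2u)} .$$

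**Theorem 2.** For every $u>0$:

(i) The ground-state energy per site, $\mathcal F(0^+,\mu)$, equals $e_0-u$ for $|\mu|\le\mu_c$ and is strictly smaller for $|\mu|>\mu_c$.

(ii) For $0<\mu<\mu_c$ there are $c_1,C_1>0$ such that, for small $T$,
$$c_1T^{3/2}e^{-(\mu_c-\mu)/T}\le n(T,\mu)-1\le C_1e^{-(\mu_c-\mu)/T}.$$

(iii) For $|\mu|<\mu_c$, $\ \mathcal F(T,\mu)=e_0-u-\dfrac{\pi T^2}{6v}+o(T^2)$ as $T\to0$.

### Previous work and what is new

Lieb and Wu [2] found the energy $e_0$ and the gap $2\mu_c$. Goldbaum [3] proved that their Bethe state exists and is the ground state, and justified their integral equations. Part (i) is an independent derivation of these zero-temperature values.

At positive temperature, Takahashi's derivation rests on the string hypothesis. The transfer-matrix treatments [4,5] assume analytic properties of the leading eigenvalue. Cavaglià, Cornagliotto, Mattelliano and Tateo [6] connected the two approaches, and Takahashi and Shiroishi [7] checked (1) numerically and against high-temperature series.

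The strongest comparable theorems I know concern other models.

- Dorlas, Lewis and Pulé [8] proved the Yang–Yang formula for the repulsive Bose gas, which has no strings. It is described in [10] as the only thermodynamic Bethe ansatz to have been established rigorously.
- Göhmann, Goomanee, Kozlowski and Suzuki [9] proved an exact formula for the XXZ chain at sufficiently high temperature.
- Faulmann, Göhmann and Kozlowski [10] obtained the $T^2$ law for the XXZ chain, conditionally on two conjectures.
- Hilfiker and Runkel [11] proved existence and uniqueness for finite systems resembling (1), with adjacency matrix of spectral radius below 2. System (1) is infinite and lies at that threshold.

Theorem 1 and Theorem 2(ii),(iii) are, to my knowledge, new. Part (iii) confirms the prediction of [12], which is the case $c=1$ of the universal law of [13].

### Method

The key idea comes from [9]. At high temperature the quantum transfer matrix is a perturbation of a rank-one matrix, uniformly in the Trotter number. Its dominant eigenvalue is therefore identified by exhibiting *one* nonzero Bethe vector whose eigenvalue is not small. We construct such a vector for the Hubbard chain, derive (1) from it, and continue analytically in $\beta$.

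We use two outside results. One is the algebraic Bethe ansatz for the XXX chain, stated in §4.2. The other is **Araki's theorem** [14]: the pressure of a quantum spin chain with a translation-invariant finite-range interaction is real analytic in the coupling constants. After a Jordan–Wigner transformation for each spin species, $H_L$ is a nearest-neighbour chain of two species of hard-core bosons. Hence $\mathcal P$ is real analytic on $\mathbb R^3$.

## 2. Solving the equations

All norms of functions are sup norms. The third line of (1) can be written $y_{\pm1}=s*(\ell(y_{\pm2})+j_\pm)$, where $j_\pm=0$ outside $[-1,1]$ and
$$j_\pm(\sin k)=\ell(\mp\ln\zeta(\pi-k))-\ell(\mp\ln\zeta(k)),\qquad |k|\le\pi/2. \tag{2}$$
For $d=0$ there is a constant solution $\bar y$, given for $n\ge1$ by
$$\ell(\bar y_n)=2\ln\frac{\sinh(n+1)a}{\sinh a},\qquad \ell(\bar y_{-n})=2\ln\frac{\sinh(n+1)b}{\sinh b},\qquad \bar y_0=\ln\frac{\cosh b}{\cosh a}.$$
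These formulas extend by continuity to $a=0$ and $b=0$.

**Lemma 3.** The existence and uniqueness assertions of Theorem 1 hold. The solution $y^\beta$ satisfies $\sup_n\|y^\beta_n-\bar y_n\|<\infty$, and each component is continuous in $(a,b)$.

Moreover, there are $\delta,\delta_1>0$ such that, for complex $d$ with $\|d-\beta\kappa\|<\delta$, (1) has exactly one solution with $\sup_n\|y_n-y_n^\beta\|\le\delta_1$. Its functional $\mathcal I[d]$ is holomorphic in $d$.

*Proof.* Write (1) as $y=\Phi_d(y)$, and let $|y|=(\|y_n\|)_n$. For $0\le\theta<1$ define
$$(\Pi D)_n=\tfrac12(\theta_{n-1}D_{n-1}+\theta_{n+1}D_{n+1}),\qquad \theta_0=\theta,\quad\theta_n=1\ \ (n\ne0).$$
This operator has two properties.

(a) Let $\mathbf 1$ be the indicator of $\{\pm1\}$. Then $\sum_{j\ge0}\Pi^j\mathbf 1\le2/(1-\theta)$, because this constant solves $D=\Pi D+\mathbf 1$.

(b) If $0\le D\le\Pi D$ and $D_n=o(|n|)$, then $D=0$. Indeed $D$ is convex on $\mathbb Z$ and sublinear, hence constant, and then $D_1\le\frac{1+\theta}2D_1$.

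For real arguments, $0<\ell'<1$ and $|\ell'(t)-\ell'(t')|\le\tanh(|t-t'|/4)$. When $d=\beta\kappa$, the two arguments in (2) differ by $4\beta\cos k$. So for real $y,\hat y$,
$$|\Phi_d(y)-\Phi_d(\hat y)|\le\Pi\,|y-\hat y|,\tag{3}$$
with $\theta=\tanh|\beta|$. Uniqueness follows from (b). Since $|\Phi_d(\bar y)-\bar y|\le2|\beta|\mathbf 1$, property (a) shows that the iterates of $\bar y$ converge in each component, uniformly in $(a,b)$, and stay within a bounded distance of $\bar y$. This proves the first part.

For $|\operatorname{Im}t|\le\pi/2$ we have $|\ell'|\le1$ and $|\ell''|\le1/2$. Choose $\delta_1>0$ with $\theta:=\tanh|\beta|+2\delta_1<1$. Then (3) holds for complex $d,y,\hat y$ within $\delta_1$ of $\beta\kappa,y^\beta,y^\beta$. Also $|\Phi_d(y^\beta)-y^\beta|\le\|d-\beta\kappa\|\mathbf 1$. With $\delta=(1-\theta)\delta_1/2$, the iterates of $y^\beta$ remain in this neighbourhood by (a). They are holomorphic in $d$, and each component converges uniformly in $d$. Uniqueness again follows from (b). ∎

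In particular, $\mathcal I$ at $d=\beta\kappa$ is real analytic in $\beta\in\mathbb R$ and continuous in $(a,b)$. By Araki's theorem, **it suffices to prove the formula of Theorem 1 for small $|\beta|$, with $a,b>0$ and $a\neq b$.** Such $a,b$ are fixed in §§3–6. We identify $\uparrow,\downarrow$ with $\sigma=+1,-1$.

## 3. The quantum transfer matrix

Let $N$ be even. Put $\varepsilon=\beta/N$, $S=\sinh\varepsilon$, $C=\cosh\varepsilon$, and define $h=u\varepsilon+O(\varepsilon^3)$ by Shastry's relation [15]
$$\sinh2h=2uS/C^2.\tag{4}$$
In the hard-core boson representation let
$$g_j=\exp\Big(\varepsilon\sum_\sigma(c^\dagger_{j\sigma}c_{j+1,\sigma}+\text{h.c.})\Big),\qquad V_j=e^{-h(2n_{j\uparrow}-1)(2n_{j\downarrow}-1)},$$
$$Z_L^N=\operatorname{Tr}\big[e^{\mathcal N}(V_1g_1V_2g_2\cdots g_{L-1}V_L)^N\big].$$
By Trotter's formula, $Z^N_L\to Z_L^\infty=\operatorname{Tr}e^{-\beta H_L+\mathcal N}$. Put $\Lambda^0=2\cosh a+2\cosh b$.

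**Lemma 4.** There is $r_0>0$, independent of $N\le\infty$, with the following property. For complex $|\beta|<r_0$, the series $\sum_LZ^N_Lt^L$ extends meromorphically to $|t|\le1$ with exactly one pole $t=1/\Lambda_N(\beta)$, which is simple. The functions $\Lambda_N=\Lambda^0+O(\beta)$ are holomorphic, uniformly in $N$, and converge to $\Lambda_\infty$. For real $\beta$, $\ln\Lambda_\infty=\mathcal P$.

*Proof.* Expand every gate as $1+(g-1)$. Let $\omega_j$ be the sum of those terms of $Z^N_j$ in which every bond carries at least one factor $g-1$. The trace factorizes across an unused bond, so with $Z_0^N=1$,
$$\sum_{L\ge0} Z^N_Lt^L=\Big(1-\sum_{j\ge1}\omega_jt^j\Big)^{-1}.$$
Each bond contributes at most $(1+\|g-1\|)^N-1\le e^{2|\beta|}-1$, and $Nh=O(\beta)$. Hence $|\omega_j|\le c_0^j|\beta|^{j-1}$ and $\omega_1=\Lambda^0+O(\beta)$, uniformly in $N$. Each $\omega_j$ is a polynomial in $Z^N_1,\dots,Z^N_j$, so these statements pass to $N=\infty$.

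The denominator is thus $1-\Lambda^0t+O(\beta)$ on $|t|\le1$. Apply the theorems of Rouché and Hurwitz. Finally, $Z_L^\infty$ is asymptotic to a nonzero multiple of $\Lambda_\infty^L$. ∎

Now read $Z^N_L$ in the space direction. For one species at site $j$, let $A_m$ be the occupation when $V_j$ acts in the $m$-th period, and $B_m$ the occupation at the end of that period, with $B_0=B_N$. Let primes refer to site $j+1$. The gate $g_j$ maps $(A_m,B'_{m-1})$ to $(B_m,A'_m)$. Its weight is $1$ for $00\to00$ and $11\to11$, $C$ for $10\to10$ and $01\to01$, and $S$ for a hop.

Let $\mathbb T$ be the matrix, indexed by the histories of sites $j$ and $j+1$, whose entries are the products of these weights with the weights of $V_j$ and $e^{\mathcal N}$ at site $j$. Then $Z_L^N$ is a matrix element of $\mathbb T^{L-1}$ between two vectors independent of $L$. So $\Lambda_N$ is an eigenvalue of $\mathbb T$. At $\beta=0$ the two histories decouple, and $\mathbb T$ has rank one. This gives the following principle.

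> **(R)** For fixed $N$, an eigenvalue of $\mathbb T$ that tends to $\Lambda^0$ as $\beta\to0$ equals $\Lambda_N$ for small $\beta$.

Encode a history by particles on a ring of $2N$ positions: position $2m$ has occupation $A_m$, and position $2m+1$ has occupation $1-B_m$. The gate takes the input cell $(2m-1,2m)$ of site $j+1$ to the output cell $(2m,2m+1)$ of site $j$ and conserves particles. After division by $S$, its zero- and two-particle weights are $1$, and its one-particle matrix is $S^{-1}\begin{pmatrix}C&1\\1&C\end{pmatrix}$. This matrix has determinant $1$, so the gate acts by its exterior powers. Also $V=e^{-h}e^{2h(n_\uparrow+n_\downarrow)}e^{-4hn_\uparrow n_\downarrow}$.

We work with $N$ particles of each species. Regard a vector $\Psi$ as a linear functional on the exterior algebra with generators $[r]_\sigma$, $1\le r\le 2N$. A configuration corresponds to the monomial listing first its $\uparrow$ and then its $\downarrow$ particles, each in increasing order. In cell $m$ write
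$$\mathsf o=[2m-1],\quad\mathsf e=[2m],\quad\mathsf o'=[2m+1],\qquad \mathsf E=e^{2h}\frac{C\mathsf o+\mathsf e}S,\quad\mathsf O=\frac{\mathsf o+C\mathsf e}S .$$
The value of $\mathbb T\Psi$ on a monomial in the positions $2,\dots,2N+1$ is obtained as follows.

- Substitute $\mathsf e\to\mathsf E$ and $\mathsf o'\to\mathsf O$ in every cell, and apply $\Psi$.
- Multiply by $e^b(S^2e^{-h})^N$, by $e^{-4h}$ for each doubly occupied even position, and by $e^{-b-\sigma a}$ if $[2N+1]_\sigma$ occurs.

Because $N$ is even, the monomials $w\,[2N+1]_\sigma$ and $[1]_\sigma w$ represent the same configuration with the same sign. The same holds when both spins are moved.

## 4. One Bethe vector

Until §6.3, $N$ is fixed and all limits are taken as $\varepsilon\downarrow0$. Put
$$x=\frac{z-1/z}{2i},\qquad\alpha(z)=(e^h+Se^{-h}z)^N,\qquad\gamma(z)=(e^{-h}-Se^h/z)^N .$$
Write $f^{[n]}(x)=f(x+inu)$ and $f^\pm=f^{[\pm1]}$.

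### 4.1 The roots

We construct polynomials $Q_\uparrow,Q_\downarrow$ of degree $N$ in $x$, and points $z_1,\dots,z_{2N}$, such that the $x_j=x(z_j)$ are the zeros of
$$W=e^aQ_\uparrow^+Q_\downarrow^--e^{-a}Q_\uparrow^-Q_\downarrow^+$$
and
$$\gamma Q_\sigma^-+e^{b+\sigma a}\alpha Q_\sigma^+=0\quad\text{at every }z_j,\text{ for both }\sigma.\tag{5}$$

Use the variables $Z=Sz$ and $X=2iSx=Z-S^2/Z$. The shifts become $X\mp2uS$, and at $\varepsilon=0$ we have $\alpha=(1+X)^N$ and $\gamma=1$. Take $Q_\sigma$ monic in $X$, with roots near those of
$$Q^0_\sigma(X)=(1+X)^N+e^{\sigma a-b}.$$
These $2N$ roots are distinct and differ from $0$ and $-1$. The zeros $X_j$ of $W$, and the nearby values $Z_j$, are analytic in $\varepsilon$ and in the roots of the $Q_\sigma$. At $\varepsilon=0$ they equal those roots.

Impose equation (5) with index $\sigma$ at the $N$ zeros of $W$ near the roots of $Q_{-\sigma}$. At $\varepsilon=0$ this says that $Q_\sigma Q^0_{-\sigma}$ vanishes at the roots of $Q_{-\sigma}$. It is solved by $Q_\sigma=Q^0_\sigma$, with a diagonal invertible Jacobian. The implicit function theorem gives a solution for small $\varepsilon$.

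The remaining equations (5) follow. Indeed $W(x_j)=0$ makes the two vectors $(Q_\sigma^-,e^{\sigma a}Q_\sigma^+)(x_j)$ proportional, and the one on which we imposed (5) is nonzero.

The differences $x_i-x_j$, $i\ne j$, tend to infinity. Each root $w$ of $Q_\uparrow$, in the variable $x$, has one partner $x_j$ with the same limit in the variable $X$. For this partner, $W(x_j)=0$ gives $x_j-w+iu=(e^{-2a}+o(1))(x_j-w-iu)$. Hence
$$x_j-w\to-iu\coth a.\tag{6}$$

### 4.2 The spin amplitudes

Let $\mathsf P$ be the flip on $\mathbb C^2\otimes\mathbb C^2$, and set $\mathsf R(x)=(x+2iu\mathsf P)/(x+2iu)$ and $\mathsf K=\operatorname{diag}(e^{-b-a},e^{-b+a})$. On $(\mathbb C^2)^{\otimes2N}$ define
$$\mathsf t(x)=\operatorname{tr}_0\mathsf K_0\,\mathsf R_{0,2N}(x-x_{2N})\cdots\mathsf R_{01}(x-x_1).$$
Let $\mathsf B(x)$ be the upper right entry, in space $0$, of this product of $\mathsf R$-matrices.

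The algebraic Bethe ansatz [16] states the following. Suppose a polynomial $Q$ has simple roots $w\neq x_j\pm iu$, each satisfying
$$e^{-a}Q(w-2iu)W(w+iu)+e^aQ(w+2iu)W(w-iu)=0.$$
Then $A=\prod_w\mathsf B(w-iu)\,|\uparrow\cdots\uparrow\rangle$ satisfies $\mathsf t(x_j)A=e^{-b-a}(Q^-/Q^+)(x_j)\,A$.

The hypothesis holds for $Q=Q_\uparrow$, by (6) and the definition of $W$. So (5) gives
$$\mathsf t(x_j)A=-(\alpha/\gamma)(z_j)\,A.\tag{7}$$

Following Yang [17], define vectors $A_\pi$ for permutations $\pi$ by $A_{\rm id}=A$ and
$$A_{\pi\circ(l,l+1)}=-\mathsf P_{l,l+1}\mathsf R_{l,l+1}(x_{\pi(l)}-x_{\pi(l+1)})A_\pi .\tag{8}$$
This is consistent by the Yang–Baxter equation and $\mathsf R(x)\mathsf R(-x)=1$. The operators in (8) intertwine the transfer matrices with permuted $x_j$. Thus $A_\pi$ satisfies (7) for the ordering $\pi$.

### 4.3 The eigenvector

Let $\lambda=-(e^{-h}-Se^h/z)/(e^h+Se^{-h}z)$, so that $\lambda^N=\gamma/\alpha$. Define a plane wave on the symbols $[r]$, $r\in\mathbb Z$, extended linearly, by
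$$\chi_z[2m]=C\lambda^m,\qquad\chi_z[2m-1]=-(1+Se^{-2h}z)\lambda^m .$$
Substitution gives
$$\chi_z(\mathsf E)=-z\chi_z(\mathsf e),\qquad\chi_z(\mathsf O)=-z\chi_z(\mathsf o'),\tag{9}$$
$$\chi_z(\mathsf o-e^{-2h}\mathsf o')=-\lambda^m(1+e^{-4h}+2iSe^{-2h}x).\tag{10}$$
On words of length $2N$ in the *free* algebra generated by the $[r]_\sigma$, define
$$F\big([r_1]_{\sigma_1}\cdots[r_{2N}]_{\sigma_{2N}}\big)=\sum_\pi A_\pi^{\sigma_1\dots\sigma_{2N}}\prod_l\chi_{z_{\pi(l)}}[r_l].$$
We have $\mathsf t(x_1)=\mathsf K_1\mathsf R_{1,2N}(x_1-x_{2N})\cdots\mathsf R_{12}(x_1-x_2)$. Applying (8) $2N-1$ times and then (7) therefore yields, for every word $w$,
$$F([1]_\sigma w)=e^{-b-\sigma a}F(w\,[2N+1]_\sigma).\tag{11}$$

For linear combinations $f,g$ of position symbols put $\{f,g\}=f_\uparrow g_\downarrow+g_\downarrow f_\uparrow$. We claim that the following relations hold under $F$, at any two adjacent places of a word:
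$$f_\sigma f_\tau+f_\tau f_\sigma=0,\tag{12}$$
$$\mathsf e_\uparrow\mathsf e_\downarrow+\frac{e^{2h}}C\{\mathsf e,\mathsf o'\}=e^{4h}\,\mathsf D,\qquad\text{where }\ \mathsf D:=\mathsf e_\uparrow\mathsf e_\downarrow+\frac1C\{\mathsf e,\mathsf o\}.\tag{13}$$
To see this, pair the terms of $F$ that differ by exchanging the two places. Let them have rapidities $(x,x')$, $(x',x)$ and amplitudes $\mathsf A,\mathsf A'$. By (8), $\mathsf A'=-\mathsf A$ on symmetric tensors, and $\mathsf A'=\frac{x-x'-2iu}{x-x'+2iu}\mathsf A$ on antisymmetric tensors. The first fact gives (12). By (4), (10) and (12), relation (13) reduces to
$$2u(\mathsf A+\mathsf A')^{\uparrow\downarrow}=i\big[(x'\mathsf A+x\mathsf A')^{\uparrow\downarrow}+(x\mathsf A+x'\mathsf A')^{\downarrow\uparrow}\big],$$
which holds in both cases. From now on we compute modulo (12) and (13). Note that (12) makes $\{\cdot,\cdot\}$ antisymmetric.

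Define $\Psi$ on monomials ordered by position, with $\uparrow$ before $\downarrow$ at equal positions, as follows: replace each pair $\mathsf e_\uparrow\mathsf e_\downarrow$ by $\mathsf D$, and apply $F$.

**Proposition 5.** For small $\varepsilon>0$, $\Psi$ is a nonzero eigenvector of $\mathbb T$, and
$$\Lambda_N=e^b(S^2e^{-h})^N\prod_jz_j .\tag{14}$$

*Proof.* In one cell, the exterior algebra has a basis of monomials ($\mathsf o$-word)$\wedge$($\mathsf O$-word). Let $\iota$ be the linear map sending each of them to the same word in the free algebra. By (12),
$$\iota(\mathsf o_\sigma\wedge Y)=\mathsf o_\sigma\,\iota(Y),\qquad\iota(Y\wedge\mathsf O_\sigma)=\iota(Y)\,\mathsf O_\sigma\tag{15}$$
for every $Y$. From $\mathsf e=(S\mathsf O-\mathsf o)/C$ and $\mathsf E=e^{2h}(S\mathsf o+\mathsf O)/C$ we get
$$\iota(\mathsf e_\uparrow\wedge\mathsf e_\downarrow)=\mathsf D,\qquad\iota(\mathsf E_\uparrow\wedge\mathsf E_\downarrow)=\mathsf E_\uparrow\mathsf E_\downarrow+\frac{e^{2h}}C\{\mathsf E,\mathsf O\}.\tag{16}$$
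The first identities in (15) and (16) show that $\Psi(Y_1\wedge\dots\wedge Y_N)=F(\iota Y_1\cdots\iota Y_N)$ whenever $Y_m$ belongs to cell $m$.

In the computation of $\mathbb T\Psi$, each $Y_m$ has the form ($\mathsf E$-word)$\wedge$($\mathsf O$-word). The second identities in (15) and (16) evaluate $\iota Y_m$. By (9) we may then replace all letters $\mathsf E,\mathsf O$ by $\mathsf e,\mathsf o'$, at the cost of the factor $\prod_j(-z_j)=\prod_jz_j$. By (13), each doubly occupied even position produces $e^{4h}\mathsf D$, which cancels its weight $e^{-4h}$. Finally, (11) moves the letters at $2N+1$ to position $1$ and absorbs their weights. Thus $\mathbb T\Psi$ is $\Psi$ times the right side of (14).

By (6), each $\mathsf B(w-iu)$ tends to $2/(1+\coth a)$ times the spin-lowering operator at the partner of $w$. So $A$ tends to a nonzero multiple of a basis vector. The operators in (8) tend to $-\mathsf P$. Hence the amplitude of the configuration with all odd positions doubly occupied tends to a nonzero multiple of a product of two Vandermonde determinants in the distinct numbers $\lim\,(-1/(1+Z_j))$. Therefore $\Psi\ne0$.

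The eigenvalue equals $e^{b-Nh}\prod_jZ_j$, which tends to $e^bQ^0_\uparrow(0)Q^0_\downarrow(0)=\Lambda^0$. Apply (R). ∎

## 5. A matrix functional equation

We now derive from the Bethe roots a finite-$N$ version of the functional system of [6].

Write $\tilde f(z)=f(-1/z)$. The Laurent polynomials with $\tilde f=f$ are exactly the polynomials in $x$. Let $\langle\cdot,\cdot\rangle$ be the determinant on $\mathbb C^2$, and put $\xi^t=e^{tx/(2iu)}$. In §§5–6 primes are labels, not derivatives. By (4),
$$\alpha\tilde\alpha=\varphi^-,\qquad\gamma\tilde\gamma=\varphi^+,\qquad\text{where }\varphi(x)=\big((1-S^2)\cosh2h+2iSx\big)^N.\tag{17}$$

Rescale so that $Q_\sigma(0)=1$, and put $R(z)=\prod_j(1-z/z_j)$. Then $Q_\sigma,R,\alpha,\gamma,\varphi\to1$ coefficientwise in $z$. Comparing zeros gives $W=cR\tilde R$ with a constant $c\to2\sinh a$. Let $\mathbf m=(\xi^{b+\sigma a}Q_\sigma)_\sigma$. By (5),
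$$\gamma\mathbf m^-+\alpha\mathbf m^+=\xi^bR\,\mathbf p,\qquad\mathbf p=(\xi^{\sigma a}P_\sigma)_\sigma,\tag{18}$$
where $P_\sigma$ is a polynomial in $1/z$ of degree at most $2N$. Coefficientwise, $P_\sigma\to2\cosh\frac{b+\sigma a}2$.

In the variable $X'=-S/z$, the polynomial $P_\sigma$ tends to a nonzero multiple of
$$\big((1+X')^N+e^{\sigma a-b}\big)\big((1+X')^N+e^{\sigma a+b}\big).$$
Since $a,b>0$ and $a\ne b$, the polynomials $P_\uparrow,P_\downarrow$ have degree exactly $2N$ and are coprime for small $\varepsilon$.

**Lemma 6.** There are polynomials $Q'_\sigma(x)$ and $R'(z)$, of degrees at most $N$ and $2N$, such that $\mathbf m'=(\xi^{-b+\sigma a}Q'_\sigma)_\sigma$ satisfies
$$\gamma\mathbf m'^-+\alpha\mathbf m'^+=\xi^{-b}R'\,\mathbf p,\qquad\langle\mathbf m,\mathbf m'\rangle=-c\varphi .$$
Coefficientwise, $R'\to\Lambda^0/(2\sinh b)$.

*Proof.* The $Q_\sigma$ are coprime, so we can choose $Q'_\sigma$ of degree below $N$ with $\langle\mathbf m,\mathbf m'\rangle=\varphi$. By (17),
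$$\langle\gamma\mathbf m^-+\alpha\mathbf m^+,\gamma\mathbf m'^-+\alpha\mathbf m'^+\rangle=\alpha\gamma\,\Xi,\qquad \Xi=\gamma\tilde\alpha+\alpha\tilde\gamma+\langle\mathbf m^-,\mathbf m'^+\rangle+\langle\mathbf m^+,\mathbf m'^-\rangle .$$
Here $\Xi$ is a polynomial in $x$ of degree at most $2N$. It vanishes at every $x_j$ by (18), because $\alpha\gamma\ne0$ at $z_j$. So $\Xi$ is a constant multiple of $W$. Replacing $Q'_\sigma$ by $Q'_\sigma+tQ_\sigma$ adds $2t\sinh b\cdot W$ to $\Xi$, so we can arrange $\Xi=0$.

Coprimality of the $P_\sigma$ now gives the first equation of the lemma, with $R'$ a Laurent polynomial. The powers of $z$ in $R'P_\sigma$ lie in $[-2N,2N]$, and the extreme powers in $P_\sigma$ are $-2N$ and $0$. So $R'$ is a polynomial of degree at most $2N$.

Temporarily scale the coefficient vector of $(Q'_\uparrow,Q'_\downarrow,R')$ to have norm one. Every limit point satisfies
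$$e^{(b-\sigma a)/2}Q_\sigma'^-+e^{(\sigma a-b)/2}Q_\sigma'^+=2\cosh\tfrac{b+\sigma a}2\;R'(z).$$
The left side is invariant under $z\mapsto-1/z$, so $R'$ is constant. The operator on the left preserves degrees, so $Q'_\sigma=R'\cosh\frac{b+\sigma a}2/\cosh\frac{b-\sigma a}2$. In particular $R'\ne0$, and the limit of $\langle\mathbf m,\mathbf m'\rangle$ is $-4R'\sinh a\sinh b/\Lambda^0\neq0$. Rescaling to $\langle\mathbf m,\mathbf m'\rangle=-c\varphi$ gives the stated limit. ∎

Let $M(x)$ be the matrix with columns $\mathbf m,\mathbf m'$, and put $\mathbf q=(\xi^{-b}\tilde R',-\xi^b\tilde R)$. Then $\det M=-c\varphi$, and for all $\mathbf v\in\mathbb C^2$,
$$(\gamma M^-+\alpha M^+)\mathbf v=\langle\tilde{\mathbf q},\mathbf v\rangle\,\mathbf p,\qquad(\tilde\gamma M^-+\tilde\alpha M^+)\mathbf v=\langle\mathbf q,\mathbf v\rangle\,\tilde{\mathbf p}.\tag{19}$$
Put $\Delta=\alpha\tilde\gamma-\gamma\tilde\alpha\not\equiv0$. Pairing (18) with its tilde and using $\langle\mathbf m^+,\mathbf m^-\rangle=\xi^{2b}cR\tilde R$ gives $\langle\mathbf p,\tilde{\mathbf p}\rangle=c\Delta$. From (19),
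$$\Delta M^+\mathbf v=\tilde\gamma\langle\tilde{\mathbf q},\mathbf v\rangle\mathbf p-\gamma\langle\mathbf q,\mathbf v\rangle\tilde{\mathbf p}.$$
Taking determinants gives $\langle\tilde{\mathbf q},\mathbf q\rangle=\Delta$. Setting $\mathbf v=\mathbf q$ then yields
$$M^+\mathbf q=\tilde\gamma\,\mathbf p,\qquad M^-\mathbf q=-\tilde\alpha\,\mathbf p.\tag{20}$$

## 6. Proof of Theorem 1

### 6.1 Derivation of (1)

A function of $z$ is now also regarded as a function of $x\notin[-1,1]$, through the branch $|z(x)|>1$. Shifts refer to this branch, and a tilde is applied before a shift. For $x=\sin k$ with $\cos k>0$, we have $z(x-i0)=e^{ik}$ and $z(x+i0)=e^{i(\pi-k)}$. On the unit circle $z=e^{ik}$, the tilde is the map $k\mapsto\pi-k$.

If $f$ is bounded and holomorphic in $|\operatorname{Im}x|<u$ and continuous on the closure, then on $\mathbb R$
$$f=s*(f^++f^-).\tag{21}$$
This is Cauchy's formula with the kernel $1/\big(4iu\sinh\frac{\pi(t-x)}{2u}\big)$.

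For $n\ge1$ define
$$T_n=\frac{\langle\mathbf p^{[n]},\mathbf p^{[-n]}\rangle}c,\qquad T'_n=\langle\mathbf q^{[n]},\mathbf q^{[-n]}\rangle,\qquad\eta_n=\frac{T_nT_{n+2}}{T_1^{[n+1]}T_1^{[-n-1]}},$$
and define $\eta'_n$ from the $T'_n$ in the same way.

The functions $P_\sigma,\tilde R,\tilde R'$ converge to constants uniformly on $|z|\ge1$. Hence, uniformly over $n\geq1$ and $|z|,|z'|\ge1$ with $x(z)-x(z')=2inu$,
$$\frac{\langle\mathbf p(z),\mathbf p(z')\rangle}c=\Lambda^0\frac{\sinh na}{\sinh a}(1+o(1)),\qquad\langle\mathbf q(z),\mathbf q(z')\rangle=\Lambda^0\frac{\sinh nb}{\sinh b}(1+o(1)).\tag{22}$$
So every factor below is a positive constant times $1+o(1)$, and principal logarithms may be taken factor by factor. Put $y_n=\ln\eta_n$ and $y_{-n}=\ln\eta_n'$, and define $y_0$ by the second line of (1). By (22), $\sup_n\|y_n-\bar y_n\|\to0$. Moreover (21) applies to $\ln T_2$, to $\ln T_2'$, and to each $y_n$ with $n\ne0$.

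The Plücker identity for the four vectors $\mathbf p^{[\pm n]},\mathbf p^{[\pm(n+2)]}$ gives
$$1+\eta_n=\frac{T_{n+1}^+T_{n+1}^-}{T_1^{[n+1]}T_1^{[-n-1]}},\tag{23}$$
and likewise with primes. Hence $\eta_n^+\eta_n^-=(1+\eta_{n-1})(1+\eta_{n+1})$ for $n\ge2$, and likewise with primes. By (21), this is the last line of (1).

For $n=1$ the shifts reach the cut. We obtain $\eta_1^+\eta_1^-=(1+\eta_2)\Gamma$, where $\Gamma=1$ outside $(-1,1)$ and
$$\Gamma(\sin k)=\frac{\langle\mathbf p^{[2]},\mathbf p\rangle\langle\tilde{\mathbf p},\mathbf p^{[-2]}\rangle}{\langle\mathbf p^{[2]},\tilde{\mathbf p}\rangle\langle\mathbf p,\mathbf p^{[-2]}\rangle},\qquad z=e^{ik},\ \cos k>0.$$
The same holds for $\eta_1'$, with a factor $\Gamma'$ built from $\mathbf q$.

For any $z=e^{ik}$ define
$$\zeta(k)=\frac{\tilde\alpha\,\alpha^{[2]}\,T_2'}{\tilde\gamma\,\tilde\gamma^{[-2]}\,T_2},\qquad\text{so that}\qquad\frac\zeta{\tilde\zeta}=\frac{\tilde\alpha\gamma}{\alpha\tilde\gamma}.$$
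By (20), $M^+\mathbf q^{[2]}=-\tilde\alpha^{[2]}\mathbf p^{[2]}$ and $M^-\mathbf q^{[-2]}=\tilde\gamma^{[-2]}\mathbf p^{[-2]}$. By (17), $\det M^+=-c\,\alpha^{[2]}\tilde\alpha^{[2]}$ and $\det M^-=-c\,\alpha\tilde\alpha$. Put $\mathbf v=\mathbf q^{[-2]}$ in the second equation of (19) and pair the result with $M^+\mathbf q^{[2]}$. This gives
$$c\,\tilde\gamma\tilde\gamma^{[-2]}T_2\,(1+\zeta)=\langle\mathbf p^{[2]},\tilde{\mathbf p}\rangle\langle\mathbf q,\mathbf q^{[-2]}\rangle .$$
Applying $M^-$ to the pair $(\mathbf q,\mathbf q^{[-2]})$, and $M^+$ to the pair $(\mathbf q^{[2]},\tilde{\mathbf q})$, gives
$$c\alpha\langle\mathbf q,\mathbf q^{[-2]}\rangle=\tilde\gamma^{[-2]}\langle\mathbf p,\mathbf p^{[-2]}\rangle,\qquad c\alpha^{[2]}\langle\mathbf q^{[2]},\tilde{\mathbf q}\rangle=\gamma\langle\mathbf p^{[2]},\tilde{\mathbf p}\rangle .$$
Therefore
$$1+\zeta=\frac{\langle\mathbf p^{[2]},\tilde{\mathbf p}\rangle\langle\mathbf p,\mathbf p^{[-2]}\rangle}{c^2\,\alpha\tilde\gamma\,T_2},\qquad1+\frac1\zeta=\frac{\langle\mathbf q^{[2]},\tilde{\mathbf q}\rangle\langle\mathbf q,\mathbf q^{[-2]}\rangle}{\tilde\alpha\gamma\,T_2'}.\tag{24}$$
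It follows that $\Gamma=(1+1/\tilde\zeta)/(1+1/\zeta)=e^{j_+}$ and $\Gamma'=(1+\tilde\zeta)/(1+\zeta)=e^{j_-}$. By (21), this is the third line of (1).

Finally, apply $M$ to the pair $(\mathbf q^+,\mathbf q^-)$. By (20) and (17), $T_1'=e^\Theta T_1$ with $\Theta=\ln(\tilde\alpha^+/\gamma^-)$. So (23) and (21) give
$$y_0=\ln(T_2'/T_2)-s*(\Theta^{[2]}+\Theta^{[-2]}).$$
This is the first line of (1), with driving term
$$d_N(k)=\ln\frac{\tilde\alpha\,\alpha^{[2]}}{\tilde\gamma\,\tilde\gamma^{[-2]}}+\big(s*(\Theta^{[2]}+\Theta^{[-2]})\big)(\sin k).\tag{25}$$
For small $\varepsilon$, the sequence $y$ is therefore the solution provided by Lemma 3 near $d=0$.

### 6.2 The eigenvalue

The function $\ln T_1$ is holomorphic on the Riemann sphere minus the two segments $[-1,1]\pm iu$. By Cauchy's formula,
$$\ln T_1=t_\infty+f^++g^-,$$
where $t_\infty=\ln T_1(\infty)$. Here $f,g$ are holomorphic in $|z|>1$, continuous up to the circle, and zero at infinity. By (24) and (23),
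$$\ln(1+\zeta)=2t_\infty+f+\tilde g+f^{[2]}+g^{[-2]}-\ln T_2-\ln(\alpha\tilde\gamma),$$
$$\ell(y_1)=\ln T_2^++\ln T_2^--2t_\infty-f^{[3]}-f^{[-1]}-g^{[1]}-g^{[-3]}.$$

We need two integration rules. First, for $\psi$ as in (21),
$$\int\rho_0\,\psi(\sin k)\,dk=\int\psi(\sin k)\frac{dk}{2\pi}=\int\sigma_0(\psi^++\psi^-)\,dx .$$
Second, $f$ has mean zero on the circle, and Poisson's formula gives $K*f(\cdot\pm i0)=f^\pm$. Hence
$$\int\rho_0f\,dk=\int\sigma_0(f^--f^+)\,dx,\qquad\text{and similarly}\qquad\int\rho_0\,\tilde g\,dk=\int\sigma_0(g^+-g^-)\,dx .$$
Apply the first rule to $\psi=f^{[2]}+g^{[-2]}-\ln T_2$. All terms of $\mathcal I$ containing $f$, $g$ or $T_2$ cancel. Since $\int\rho_0=1$ and $\int\sigma_0=1/2$,
$$\mathcal I[d_N]=t_\infty-\int\rho_0\ln(\alpha\tilde\gamma)\,dk .$$

Let $\nu_\sigma$ be the coefficient of $z^N$ in $Q_\sigma$. The coefficients of $z^{2N}$ in $W=cR\tilde R$ and in (18) give
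$$c=2\sinh a\;\nu_\uparrow\nu_\downarrow\prod_jz_j,\qquad P_\sigma(\infty)=e^{(b+\sigma a)/2}(Se^{-h})^N\nu_\sigma\prod_jz_j .$$
By (14), $T_1(\infty)=2\sinh a\,P_\uparrow(\infty)P_\downarrow(\infty)/c=e^{-Nh}\Lambda_N$. Hence
$$\ln\Lambda_N=Nh+\int\rho_0\ln(\alpha\tilde\gamma)\,dk+\mathcal I[d_N].\tag{26}$$

### 6.3 The Trotter limit

We have proved (26) for $\beta>0$ in an interval that may depend on $N$. In (25), however, $\alpha$ and $\tilde\gamma$ are evaluated only at bounded $z$, while $\tilde\alpha$ and $\gamma$ are evaluated only at $|z|\ge1$. So $d_N$ is holomorphic in $\beta$ on a fixed disc, with $\|d_N\|=O(|\beta|)$ uniformly in $N$. By Lemmas 3 and 4, both sides of (26) are holomorphic on a disc independent of $N$. The identity therefore holds throughout that disc.

As $N\to\infty$, we have $Nh\to\beta u$, $\ln\alpha\to\beta(u+z)$ and $\ln\gamma\to-\beta(u+1/z)$, uniformly on the sets just described. For real $x$ and $n\ge1$,
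$$z^{[-n]}-z^{[n]}=2G_n+2nu,\qquad1/z^{[-n]}-1/z^{[n]}=2G_n-2nu .$$
Applying (21) to $1/z^{[-2]}-1/z^{[2]}$ gives $G_2=s*(G_1+G_3)$. Hence, uniformly in $k$,
$$d_N\to\beta\big(-2\cos k-2G_2+2s*(G_3-G_1)\big)=\beta\kappa .$$
Since $\rho_0$ is even, $\int\rho_0\ln(\alpha\tilde\gamma)\,dk\to2\beta\int\rho_0e^{ik}dk=-\beta e_0$.

Thus (26) and Lemma 4 give $\mathcal P=\beta(u-e_0)+\mathcal I[\beta\kappa]$ for small real $\beta$. By the reduction at the end of §2, Theorem 1 follows. ∎

## 7. Proof of Theorem 2

Put $\varpi=\pi/2u$.

**Lemma 7.** We have $\rho_0>0$ and $\max\kappa=\kappa(\pi)=-\mu_c$.

*Proof.* Apply the Cauchy formula behind (21) to $\psi=G$ and $\psi=1/G$, in the strip slit along the real rays $|t|\ge1$. For $|x|<1$ it gives
$$\psi(x)=2(s*\operatorname{Re}\psi^+)(x)+\int_{|t|>1}\frac{\psi(t+i0)-\psi(t-i0)}{4iu\sinh\varpi(t-x)}\,dt,$$
where $G(t\pm i0)=\mp i\operatorname{sgn}(t)\sqrt{t^2-1}$.

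For $\psi=1/G$ the last integral is positive. Also $\int K(x-\sin k)\,dk=2\operatorname{Re}(1/G^+)$. Hence $0<2\pi K*\sigma_0<1/G$ on $(-1,1)$, which gives $\rho_0>0$.

For $\psi=G$, $\cos k<0$ and $x=\sin k$, the formula reads
$$\kappa(k)=-\frac1u\int_1^\infty\sqrt{t^2-1}\Big(\frac1{\sinh\varpi(t-x)}+\frac1{\sinh\varpi(t+x)}\Big)dt .$$
By convexity of $1/\sinh$, this is largest at $x=0$. For $\cos k\ge0$ use $\kappa(k)=\kappa(\pi-k)-4\cos k$. ∎

**Lemma 8.** Let two real families of bounded functions solve $y_n=s*(\ell_{n-1}+\ell_{n+1})$, $\ell_n=\ell(y_n)$, for $1\le n\le m$, with prescribed bounded end terms $\ell_0,\ell_{m+1}$. Mark the second family by hats. Then
$$y_n-\hat y_n\le\max\big(\|(\ell_0-\hat\ell_0)_+\|,\|(\ell_{m+1}-\hat\ell_{m+1})_+\|\big).$$
If $m=\infty$ and $\sup_n\|y_n-\hat y_n\|<\infty$, then $y_n-\hat y_n\le\|(\ell_0-\hat\ell_0)_+\|$.

*Proof.* The sequence $\|(y_n-\hat y_n)_+\|$, completed by the stated end values, is convex. A bounded convex sequence on the half-line is nonincreasing. ∎

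Now take $a=0$, $\beta>0$ and $b=\beta\mu\ge0$, so that $\ell(\bar y_n)=2\ln(n+1)$ for $n\ge1$. By (2), $j_-\ge0$ and $j_+=j_--4\beta G_0\le0$. Lemma 8 gives $y_n\le\bar y_n$ for $n\ge1$, and $0\le y_{-1}-\bar y_{-1}\le\|j_-\|$. Therefore
$$\ln\cosh b\le y_0\le\ln(2\cosh b)+\tfrac12\|j_-\|,\qquad\|j_-\|\le\ln(1+\|\zeta\|).$$
If $\mu\le\mu_c$, Lemma 7 then gives $\|\zeta\|\le2\sqrt{1+\|\zeta\|}$, so $2\sqrt{1+\|\zeta\|}<5$. We obtain
$$\zeta\ge e^{\beta\kappa}\cosh b\quad\text{for all }\mu,\qquad\zeta\le5e^{\beta\kappa}\cosh b\quad\text{for }\mu\le\mu_c.\tag{27}$$

**Proof of (i).** For $\mu\le\mu_c$, $\mathcal I$ stays bounded as $\beta\to\infty$. For $\mu>\mu_c$, $\liminf\mathcal I/\beta\ge\int\rho_0(\kappa+\mu)_+\,dk>0$. Apply Theorem 1.

**Proof of (ii).** Put $D(b)=\mathcal P(\beta,0,b)-\mathcal P(\beta,0,0)$ for $0\le b\le\beta\mu_c$. By (27), $0\le j_-\le5e^{b-\beta\mu_c}$. By Lemma 8, the change in $y_1$ between $0$ and $b$ lies in $[-5e^{-\beta\mu_c},5e^{b-\beta\mu_c}]$. Also $\kappa(k)\ge-\mu_c-O((k-\pi)^2)$. Theorem 1 and (27) now give, for large $\beta$,
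$$c_2\beta^{-1/2}e^{b-\beta\mu_c}-C_2e^{-\beta\mu_c}\le D(b)\le C_2e^{b-\beta\mu_c}.$$
The function $D$ is convex and even, and $D'(b)=n(T,\mu)-1$. So $D(b)/b\le n(T,\mu)-1\le D(b+1)$, which proves (ii).

**Proof of (iii).** By (27), $\zeta$ and $j_-$ are exponentially small. It remains to show that
$$\beta\int\sigma_0\,\ell(y_1)\,dx\to\frac\pi{6v}.\tag{28}$$
We use the dilogarithm method (see [18]) with a controlled truncation.

*Truncation.* Since $\ell(y_1)\ge0$, Lemma 8 applied to the shifted sequence gives $y_{n+1}\ge\bar y_n$. Thus $2\ln(m+1)\le\ell(y_{m+1})\le2\ln(m+2)$. For $m\ge2$ and a continuous $\mathcal E\ge0$, consider
$$w_n=-\delta_{n1}\mathcal E+s*(\ell_{n-1}+\ell_{n+1}),\quad\ell_n=\ell(w_n)\quad(1\le n\le m),\qquad\ell_0=0,\quad\ell_{m+1}=2\ln(m+2).\tag{29}$$
Iterate starting from $\ell_n=\ell(\bar y_n)$. The iterates decrease. They converge geometrically at a rate independent of $\mathcal E$, because the Lipschitz matrix has spectral radius $\cos\frac\pi{m+1}$. Hence the solution is continuous under pointwise convergence of $\mathcal E$, and $\ell_1\le3e^{-\mathcal E}$.

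For $\mathcal E=4\beta\,s*G_0$ and large $\beta$, Lemma 8 gives $\|y_1-w_1\|\le2/m$. Since $0\le(\ln\ell)'\le1$, replacing $y_1$ by $w_1$ changes the left side of (28) by a factor between $e^{-2/m}$ and $e^{2/m}$.

*Scaling.* The functions $\sigma_0$ and $s*G_0$ are even, continuous and positive. As $x\to\infty$,
$$e^{\varpi x}\sigma_0(x)\to\frac{I_0(\varpi)}{2u},\qquad e^{\varpi x}(s*G_0)(x)\to I_1(\varpi).$$
Restrict to $x>0$ by symmetry and translate by $\varpi^{-1}\ln(4\beta I_1(\varpi))$. Dominated convergence gives
$$\beta\int\sigma_0\,\ell(w_1)\,dx\to\frac{\mathcal J_m}{\pi v},\qquad\mathcal J_m=\varpi\int e^{-\varpi x}\ell_1\,dx,$$
where $\mathcal J_m$, and everything below, refers to (29) with $\mathcal E=e^{-\varpi x}$.

*Evaluation.* The iteration preserves monotonicity in $x$, so the $w_n$ are nondecreasing. Their limits solve constant systems. By Lemma 8,
$$w_n(+\infty)=\bar y_n,\qquad w_1(-\infty)=-\infty,\qquad0\le w_{n+1}(-\infty)-\bar y_n\le2/m .$$
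Let $\mathcal D(t)=\int_{-\infty}^t(\ell(\tau)-\tau\ell'(\tau))\,d\tau$. Then $\mathcal D(\infty)=\pi^2/3$, and $\mathcal D'=O(n^{-2}\ln(n+1))$ on $[\bar y_n,\infty)$. Hence
$$\sum_{n=1}^m\int(\ell_n\,\partial_xw_n-w_n\,\partial_x\ell_n)\,dx=\sum_{n=1}^m\big[\mathcal D(w_n)\big]_{-\infty}^{+\infty}=\mathcal D(\bar y_m)+O(1/m).$$
Now insert (29) into the left side. The terms coupling neighbouring indices cancel, because $s$ is even, the $\ell_n$ are bounded and the $\partial_x\ell_n$ are integrable. After one integration by parts, what remains is
$$2\mathcal J_m-\ln(m+2)\,[\ell_m]_{-\infty}^{+\infty}=2\mathcal J_m+O(m^{-1}\ln m).$$
Thus $\mathcal J_m\to\pi^2/6$ as $m\to\infty$. This proves (28), and with it (iii). ∎
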